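\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs,tikz-cd}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\AAA}{\mathbb{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
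\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Fl}{\mathscr{F}\ell}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\simc}{\mathrm{sc}}
\newcommand{\Det}{\mathcal{D}_{\textrm{\'et}}}
\newcommand{\RHom}{R\mathrm{Hom}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spd}{Spd}

\title[Whittaker coefficients and the cohomology of Shimura varieties]{Whittaker coefficients and the generic part of the cohomology of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a short proof of the theorem of Yang and Zhu that the generic part of the cohomology of a Shimura variety of abelian type vanishes below the middle degree. The proof works for all primes $\ell\neq p$. Its main step shows that, at infinite level at $p$, the mod $\ell$ cohomology below the middle degree has no Whittaker coefficients. This follows from a weak Lefschetz theorem for the Hodge--Tate period map and a computation on Schubert cells. We use neither the geometric Satake equivalence nor any form of the local Langlands correspondence beyond the Satake isomorphism.
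\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Main results}
The purpose of this article is to give a short proof of the torsion vanishing theorem of Yang and Zhu \cite{YZ} for the generic part of the cohomology of Shimura varieties.

Let $(\sG,\sX)$ be a Shimura datum and put $d=\dim_\CC\sX$. For a neat open compact subgroup $K\subseteq\sG(\AAA_f)$ we write $\Sh_K$ for the Shimura variety over $\CC$, and we identify its \'etale and Betti cohomology. Fix primes $p\neq\ell$ and put $G=\sG_{\Qp}$. Let $\Lambda$ be $\overline\FF_\ell$ or $\overline\QQ_\ell$, with a chosen square root of $p$.

Suppose that $G$ is unramified and that $K=K^pK_0$, with $K^p\subseteq\sG(\AAA_f^p)$ neat and $K_0\subseteq G(\Qp)$ hyperspecial. The spherical Hecke algebra $\Lambda[K_0\backslash G(\Qp)/K_0]$ acts on the cohomology of $\Sh_K$, so we can localize the cohomology at a maximal ideal $\xi$ of this algebra. The Satake parameter of $\xi$ is an unramified homomorphism $\varphi_\xi\colon W_{\Qp}\to{}^LT(\Lambda)\subseteq{}^LG(\Lambda)$. Let $\hat{\mathfrak t}\subseteq\hat{\mathfrak g}$ be the Lie algebras of the dual groups $\hat T\subseteq\hat G$.

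\begin{defn}[{\cite[Definition 1.1]{YZ}}]
The ideal $\xi$ is \emph{generic} if $H^2(W_{\Qp},\hat{\mathfrak g}/\hat{\mathfrak t})=0$, where $W_{\Qp}$ acts through $\Ad\circ\varphi_\xi$.
\end{defn}

The following conjecture is due to Hamann and Lee \cite{HL}.

\begin{conj}\label{conj}
If $\xi$ is generic, then $H^i(\Sh_K,\Lambda)_\xi=0$ unless $d\le i\le 2d$, and $H^i_c(\Sh_K,\Lambda)_\xi=0$ unless $0\le i\le d$.
\end{conj}

The main earlier results are as follows.
\begin{enumerate}
\item Boyer \cite{Boyer} treated Harris--Taylor varieties. Caraiani--Scholze \cite{CS17,CS24} and Koshikawa \cite{Kos} treated unitary Shimura varieties at split primes, and Caraiani--Tamiozzo \cite{CT} treated Hilbert modular varieties. A quantitative form of \cite{CS24} is proved in \cite{AHTW}.
\item Hamann--Lee \cite{HL}, Daniels--van Hoften--Kim--Zhang \cite{DHKZ1} and Peng \cite{Peng} obtained further cases under stronger hypotheses on $\xi$. They work with groups for which the parameters of \cite{FS} have been compared with the classical ones.
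\item Yang--Zhu \cite[Theorem 1.5]{YZ} proved the conjecture for data of abelian type when $p>2$. For $\Lambda=\overline\FF_\ell$ they also require $\ell$ to exceed the Coxeter numbers of the simple factors of $\sG_\ad$. This is the only proof in that generality of which we are aware, and it is the one to which the recent papers \cite{DHKZ2,CHZ} refer.
\end{enumerate}

We prove the theorem of Yang and Zhu without the conditions on $p$ and $\ell$.

\begin{thm}[\S\ref{subsection-vanishing}]\label{thm-main}
Conjecture \ref{conj} holds for every Shimura datum of abelian type, every prime $p$ at which $\sG$ is unramified, and every $\ell\ne p$.
\end{thm}

\begin{rmk}
Let $D$ be the spherical Hecke operator whose Satake transform is
$$\xi\longmapsto\det\bigl(1-p^{-1}\Ad\varphi_\xi(\phi)\mid\hat{\mathfrak g}/\hat{\mathfrak t}\bigr),$$
where $\phi$ is the arithmetic Frobenius. For $\mathrm{GL}_2$ it is $p^{-2}((p+1)^2-T_p^2S_p^{-1})$. An ideal $\xi$ is generic exactly when $D\notin\xi$, and what we prove is that $D$ is nilpotent on $H^i(\Sh_K,\Lambda)$ for $i<d$. In \S\ref{subsection-levels} we extend this to every level at $p$ that contains an Iwahori subgroup. This covers the quasi-parahoric variant in \cite[Remark 1.6]{YZ}.
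\end{rmk}

We deduce Theorem \ref{thm-main} from a statement in which neither Hecke algebras nor $L$-parameters appear.

\begin{defn}
Let $G$ be a quasi-split reductive group over $\Qp$. A \emph{Whittaker datum} is a pair $(U,\psi)$, where $U$ is the unipotent radical of a Borel subgroup of $G$ and $\psi=\psi_0\circ\eta$. Here $\psi_0\colon\Qp\to\overline\FF_\ell^\times$ is a nontrivial smooth character, and $\eta\colon U\to\GG_a$ is a homomorphism over $\Qp$ that is nontrivial on each simple root group of $U_{\overline\QQ_p}$. A smooth representation $\pi$ of $G(\Qp)$ over $\overline\FF_\ell$ is \emph{degenerate} if the twisted coinvariants $\pi_{U,\psi}$ vanish for every Whittaker datum.
\end{defn}

\begin{thm}[\S\ref{subsection-Hodge}, \S\ref{subsection-abelian}]\label{thm-degenerate}
Let $(\sG,\sX)$ be of abelian type with $G$ quasi-split, and let $K^p$ be neat. For $i<d$, the representation
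$$H^i(K^p)=\varinjlim_{K_p}H^i(\Sh_{K^pK_p},\overline\FF_\ell)$$
of $G(\Qp)$ is degenerate.
\end{thm}

\subsection{Overview of the proof}
We first recall how Yang and Zhu proceed. Following the strategy of \cite{HL}, they obtain the cohomology by applying a geometric Hecke operator to a sheaf on the stack of $G$-isocrystals. They bound the stalks of this sheaf by means of compactified Igusa varieties. They show that the Hecke operator is $t$-exact at a generic parameter, using the unipotent categorical local Langlands correspondence \cite{Zhu} and exotic coherent sheaves on the Springer resolution. Finally, an $S=T$ theorem at Iwahori level matches the spectral localization with the localization at $\xi$.

None of these steps is needed here, because we test genericity with Whittaker coefficients instead of $L$-parameters. Suppose that $(\sG,\sX)$ is of Hodge type, and let $\pi_\HT$ be the Hodge--Tate period map to the flag variety $\Fl$. Then $H^i(K^p)=H^i(\Fl,\cF)$, where $\cF$ is the equivariant direct image of the constant sheaf. Given a Whittaker datum $(U,\psi)$, let $Z\subseteq\Fl$ be the complement of the open $U$-orbit. The proof has three steps.
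\begin{enumerate}
\item \emph{The restriction $H^i(\Fl,\cF)\to H^i(Z,\cF)$ is injective for $i<d$.} An element of $G(\Qp)$ contracts the open orbit to a point, and a neighborhood of this point has affinoid preimage in the minimal compactification. So this is a weak Lefschetz theorem.
\item \emph{We have $H^i(Z,\cF)_{U,\psi}=0$ for all $i$.} By the existence of the Igusa stack, $\cF$ is pulled back from $\Bun_G$. Each non-open orbit, taken modulo $U(\Qp)$, is fibered in affine spaces on which the map to $\Bun_G$ is constant. On these affine spaces $\psi$ defines a local system of Artin--Schreier type, which has no cohomology.
\item \emph{The element $D$ kills the Iwahori invariants of a degenerate representation.} This is a calculation in the Iwahori--Hecke algebra in which only $p$ is inverted.
\end{enumerate}
The first two steps prove Theorem \ref{thm-degenerate} in the Hodge type case. Degeneracy only involves $U(\Qp)$, so it passes easily to data of abelian type. The third step then leads to Theorem \ref{thm-main}.

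Apart from the general formalism of \'etale cohomology and standard facts about $\Bun_G$ and Hecke algebras, we quote three results. They are the existence of the Igusa stack (Theorem \ref{thm-igusa}), Scholze's theorem that $\pi_\HT$ is affinoid (Theorem \ref{thm-affinoid}), and Artin vanishing for affinoids (Theorem \ref{thm-artin}). Each has a counterpart on the special fiber in \cite{YZ}. We use the Igusa stack of the whole Shimura variety, constructed by Kim, whereas \cite{YZ} uses that of the good reduction locus. In return, our argument involves no integral models, Newton strata, Igusa varieties or toroidal compactifications.

Several ideas are borrowed. The use of the affineness of $\pi_\HT$ to bound cohomological degrees comes from \cite{Sch15,CS17}. Schubert cells in $\Fl$ were used to study cohomology with $p$-adic coefficients in \cite{CGH,BP}. Step (2) adapts the minuscule case of the geometric Casselman--Shalika formula \cite{FGV,NP}, with the Artin--Schreier sheaf replaced by the local system of Ramero \cite{Ram}. Theorem \ref{thm-degenerate} is analogous to the exactness of the Whittaker functional in the geometric Langlands program \cite{FR,NT}. Over $\CC$, step (3) belongs to the classical theory of the unramified principal series \cite{Mac,CaSh,Kato,Li,BaM}; see \cite{BBF,Luo} for treatments by the trivial and sign idempotents. We include proofs, since we need the results in every characteristic $\ell\neq p$. As in \cite{HL,YZ}, the passage to abelian type rests on Deligne's description of connected components \cite{Del}.

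\subsection{Notations and conventions}\label{subsection-notation}
From now on $\Lambda=\overline\FF_\ell$, unless we say otherwise, and we trivialize Tate twists. The subscripts $\der$, $\simc$ and $\ad$ denote the derived group, its simply connected cover, and the adjoint group. As in \cite{YZ}, we allow $\sG_\ad$ to have $\QQ$-factors that are compact over $\RR$. A datum $(\sG,\sX)$ is of abelian type if there are a datum $(\sG',\sX')$ of Hodge type and a central isogeny $\sG'_\der\to\sG_\der$ that identifies the adjoint data.

The functor $\pi\mapsto\pi_{U,\psi}$ is exact, because $U(\Qp)$ is an increasing union of pro-$p$ groups. Hence degenerate representations are stable under subquotients, extensions and filtered colimits. They are also stable under twisting by algebraic automorphisms of $G$. A representation is degenerate if and only if its restriction to $G_\simc(\Qp)$ is, and it suffices that its restriction to one direct factor of $G_\simc$ be degenerate.

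Let $C$ be the completion of $\overline\QQ_p$, and fix an isomorphism $\CC\simeq\overline\QQ_p$. All $v$-stacks are small and live over $*=\Spd C$. We regard rigid spaces as diamonds. We write $\Det(Y)$ for the derived category of \'etale $\Lambda$-sheaves on $Y$, and use the formalism of \cite{Sch17}: continuity (Proposition 14.9), $v$-descent (Proposition 17.3), and qcqs, proper and smooth base change (Propositions 17.6, 22.19 and 23.16). For rigid spaces we use Poincar\'e duality and the comparison with algebraic \'etale cohomology \cite{Huber}. For a locally pro-$p$ group $\Gamma$, the category $\Det([*/\Gamma])$ is the derived category of smooth representations of $\Gamma$ \cite[Theorem V.1.1]{FS}.

\section{Degenerate representations and the Iwahori--Hecke algebra}\label{section-Hecke}
In this section $G$ is an unramified reductive group over $\Qp$. We construct an element $\zeta$ of the Iwahori--Hecke algebra with two properties. The operator $D$ factors through it (Lemma \ref{lemma-identities}), and it kills the Iwahori invariants of every degenerate representation (Proposition \ref{prop-zeta}).

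\subsection{The Bernstein presentation}

\subsubsection{Relative roots}
Fix a reductive model of $G$ with $G(\Zp)=K_0$, and a Borel subgroup $B=TU$ over $\Zp$. Let $I\subseteq K_0$ be the preimage of $B(\FF_p)$, let $W_0$ be the relative Weyl group, and let $X$ be the lattice of $\Qp$-rational cocharacters of $T$. Put $R=\ZZ[p^{\pm1/2}]$, and let $A=R[X]$ be the group ring, with basis $(e^x)_{x\in X}$. Its elements are functions on $\hat T/(\phi-1)\hat T$. We write $f\mapsto\bar f$ for the involution $e^x\mapsto e^{-x}$.

Call two roots of $\hat G$ equivalent if their averages under $\phi$ are positive multiples of each other. Let $\Sigma\subseteq X$ be the set of the sums of the equivalence classes. A class with sum $a$ has one of two shapes, and we attach an element $\zeta_a\in A$ to it.
\begin{enumerate}
\item[($\mathsf A$)] The class is one $\phi$-orbit of $m$ orthogonal roots. Put $\zeta_a=1-p^{-m}e^a$.
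\item[($\mathsf{BC}$)] The class is a positive system in $m$ copies of $\mathsf A_2$. It consists of two orbits, with $2m$ and $m$ elements, each of sum $a/2$. Put $\zeta_a=(1-p^{-2m}e^{a/2})(1+p^{-m}e^{a/2})$.
\end{enumerate}
The set $\Sigma$ is a reduced root system with Weyl group $W_0$, and $B$ determines its positive roots. If $G$ is adjoint, then $X$ is the weight lattice of $\Sigma$, the fundamental weights being the sums of the $\phi$-orbits of fundamental coweights of $G$. Define
$$\zeta=\prod_{a>0}\zeta_a,\qquad\delta=\prod_{a>0}(1-e^a),\qquad c_a=\frac{\zeta_a}{1-e^a},\qquad D=\zeta\bar\zeta\in A^{W_0}.$$

\begin{lemma}\label{lemma-generic}
For $\Lambda=\overline\FF_\ell$ or $\overline\QQ_\ell$, we have $D(\xi)=\det(1-p^{-1}\Ad\varphi_\xi(\phi)\mid\hat{\mathfrak g}/\hat{\mathfrak t})$. Moreover, $\xi$ is generic if and only if $D(\xi)\neq0$.
\end{lemma}
\begin{proof}
Write $\varphi_\xi(\phi)=\hat x\phi$ with $\hat x\in\hat T(\Lambda)$. This element permutes the root spaces in a $\phi$-orbit of size $r$ cyclically. Its $r$-th power acts on them by $\pm\prod\alpha(\hat x)$, where $\alpha$ runs through the orbit. The sign is negative exactly for the smaller orbit in type $\mathsf{BC}$, since the pinned involution of $\mathfrak{sl}_3$ negates the highest root vector. This gives the determinant. For an unramified representation $V$, the group $H^2(W_{\Qp},V)$ is the space of $\phi$-coinvariants of $V(-1)$. It vanishes if and only if $1-p^{-1}\phi$ is invertible on $V$.
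\end{proof}

\subsubsection{The Hecke algebra}
Let $\cH=R[I\backslash G(\Qp)/I]$, with convolution normalized by $\mathrm{vol}(I)=1$. Let $T_g$ be the characteristic function of $IgI$ and put $q_g=[IgI:I]$. Each $T_g$ is invertible. For an open compact subgroup $K_p\supseteq I$, let $\one_{K_p}\in\cH$ be its characteristic function. We use the following facts; see \cite[\S3]{Lus} and \cite{HKP,Ros}.
\begin{enumerate}
\item The rule $e^x=q_{x(p)}^{-1/2}T_{x(p)}$, for dominant $x$, embeds $A$ in $\cH$. The $T_w$ with $w\in W_0$ form a basis of $\cH$ as a left $A$-module.
\item For a simple root $a\in\Sigma$ with reflection $s$, we have $(T_s+1)(T_s-q_s)=0$ and
$$(T_s+1)f-s(f)(T_s+1)=q_s\,c_{-a}\,(f-s(f))\qquad(f\in A).$$
Here $q_s=p^m$ in type $\mathsf A$ and $q_s=p^{3m}$ in type $\mathsf{BC}$.
\item The center of $\cH$ is $A^{W_0}$, and $f\mapsto f\one_{K_0}$ is the inverse of the Satake isomorphism. The anti-involution of $\cH$ induced by $g\mapsto g^{-1}$ acts on the center by $f\mapsto\bar f$.
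\end{enumerate}
The other common normalization of the Satake isomorphism differs by $f\mapsto\bar f$, which fixes $D$.

\subsection{Two identities}
Put $N=\dim U$. Besides $\one_{K_0}=\sum_{w\in W_0}T_w$, we consider
$$\varepsilon=\sum_{w\in W_0}\sgn(w)\,q_w^{-1}T_w.$$
The quadratic relation gives $(T_s-q_s)\one_{K_0}=0$ and $\varepsilon(T_s+1)=0$ for every simple reflection $s\in W_0$.

\begin{lemma}\label{lemma-identities}
\begin{enumerate}
\item We have $\one_{K_0}\,\zeta\,\one_{K_0}=p^ND\,\one_{K_0}$.
\item If $G$ is adjoint, then $\zeta$ lies in the two-sided ideal of $\cH$ generated by $\varepsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F$ be the fraction field of $A$. The algebra $\cH$ acts on $\cH\one_{K_0}=A\one_{K_0}\simeq A$. In both types one has $c_a+c_{-a}=1+q_s^{-1}$, so this action is given by
\begin{equation}\label{eq-Ts}
T_s+1=q_s(1+s)\,c_{-a},\qquad\text{equivalently}\qquad T_s-q_s=q_s\,c_a\,(s-1).
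\end{equation}
We obtain a homomorphism from $\cH$ to the twisted group ring $F\rtimes W_0$. It sends $T_w$ to a nonzero multiple of $w$ plus shorter terms, so it is injective. For the longest element the leading term is $p^N(\zeta/\delta)w_0$. By \eqref{eq-Ts} we have $s\one_{K_0}=\one_{K_0}$ and $\varepsilon s=-\varepsilon$. Hence both elements are determined by their coefficient of $w_0$:
\begin{equation}\label{eq-Macdonald}
\one_{K_0}=p^N\Bigl(\sum_w w\Bigr)\frac{\bar\zeta}{\bar\delta},\qquad\qquad\varepsilon=\frac\zeta\delta\,\sum_w\sgn(w)\,w.
\end{equation}
The first operator sends $\zeta\in A$ to $p^ND\sum_ww(1/\bar\delta)$. The last sum is $1$ by the Weyl denominator formula, and (1) follows.

For (2), let $\omega_1,\dots,\omega_r$ be the fundamental weights of $\Sigma$. Put $y_j=e^{\omega_j}$, and let $f_j$ be the sum of the $W_0$-orbit of $y_j$. Since $A=R[y_1^{\pm1},\dots,y_r^{\pm1}]$, there are $m_{ij}\in A\otimes_RA$ with
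$$f_i\otimes1-1\otimes f_i=\sum_jm_{ij}\,(y_j\otimes1-1\otimes y_j).$$
Write $\det(m_{ij})=\sum_ku_k\otimes v_k$, and apply the homomorphism $u\otimes v\mapsto u\,w(v)$. If $w\neq1$, the image of the matrix $(m_{ij})$ kills the nonzero vector $(y_j-w(y_j))_j$. Thus $\sum_ku_kw(v_k)=0$.

If $w=1$, the image is the Jacobian matrix $(\partial f_i/\partial y_j)$. The element $\det(y_j\,\partial f_i/\partial y_j)$ is the ratio of $df_1\wedge\dots\wedge df_r$ to $d\log y_1\wedge\dots\wedge d\log y_r$, so it is anti-invariant. It equals $y_1\cdots y_r$ plus terms that are lower in the dominance order. It is therefore the Weyl denominator $y_1\cdots y_r\,\bar\delta$, and so $\sum_ku_kv_k=\bar\delta$.

Now \eqref{eq-Macdonald} gives $\sum_ku_k\,\varepsilon\,v_k=\zeta\,\bar\delta/\delta$, and $\bar\delta/\delta$ is a unit of $A$.
\end{proof}

\subsection{Iwahori invariants of degenerate representations}
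We start with the easy half of Jacquet's lemma.

\begin{lemma}\label{lemma-Jacquet}
Let $\pi$ be a smooth representation of $G(\Qp)$ on an $R$-module. The map $\pi^I\to\pi_U$ is injective. For dominant $x$, it carries $T_{x(p)}$ to $q_{x(p)}\cdot x(p)$.
\end{lemma}
\begin{proof}
Put $g=x(p)$ and $U_0=U(\Zp)$. By the Iwahori decomposition, for $v\in\pi^I$ we have
\begin{equation}\label{eq-Up}
T_gv=\sum_{u\in U_0/gU_0g^{-1}}ugv=g\sum_{u\in g^{-1}U_0g/U_0}uv.
\end{equation}
This proves the second claim. The groups $g^{-1}U_0g$ exhaust $U(\Qp)$. So if $v$ maps to zero in $\pi_U$, then $T_gv=0$ for some $g$, and hence $v=0$.
\end{proof}

\begin{lemma}\label{lemma-epsilon}
If $\pi$ is degenerate, then $\varepsilon\,\pi^I=0$.
\end{lemma}
\begin{proof}
Let $\bar U$ be the unipotent radical opposite to $U$. Define a Whittaker datum $(\bar U,\psi)$ by taking $\eta$ from a pinning over $\Zp$ and $\psi_0$ with kernel $p\Zp$. Then $\psi$ is trivial on $\bar U(\Qp)\cap I$, and it is nontrivial on $\bar U(\Qp)\cap(I\cup IsI)$ for each simple reflection $s\in W_0$.

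Put $\tau=\pi_U$ and let $\Pi=\Ind_{B(\Qp)}^{G(\Qp)}\tau$ be the unnormalized induction. By Lemma \ref{lemma-Jacquet}, the natural map $\pi\to\Pi$ is injective on $I$-invariants. So it suffices to show that $\varepsilon f=0$ whenever $f\in\Pi^I$ comes from $\pi^I$. Since $\pi$ is degenerate, the class $[f]$ of such an $f$ in $\Pi_{\bar U,\psi}$ is zero.

For $y\in\tau^{T(\Zp)}$, let $f_y\in\Pi^I$ be the function supported on $B(\Qp)I$ with $f_y(1)=y$. Restriction to $K_0$ identifies $\Pi^I$ with the space of functions $I\backslash K_0/I\to\tau^{T(\Zp)}$. Hence we can write $f=\sum_{w\in W_0}T_wf_{y_w}$. The vectors in $(T_s+1)\Pi^I$ are fixed by the group $I\cup IsI$, so their classes in $\Pi_{\bar U,\psi}$ vanish. They are also killed by $\varepsilon$. Therefore, with $y=\sum_w\sgn(w)y_w$, we have
$$[f]=[f_y]\qquad\text{and}\qquad\varepsilon f=\varepsilon f_y.$$
The functions supported in the open cell $B(\Qp)\bar U(\Qp)$ form a $\bar U(\Qp)$-submodule $C_c^\infty(\bar U(\Qp),\tau)$ of $\Pi$, which contains $f_y$. By exactness, $f_y$ already has class zero in the twisted coinvariants of this submodule. Thus the integral of $f_y\psi^{-1}$ over $\bar U(\Qp)$ is zero. This integral is $y$ times the volume of the pro-$p$ group $\bar U(\Qp)\cap I$. So $y=0$, and $\varepsilon f=0$.
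\end{proof}

\begin{prop}\label{prop-zeta}
If $\pi$ is degenerate, then $\zeta\,\pi^I=0$.
\end{prop}
\begin{proof}
The element $\zeta$ comes from the Iwahori--Hecke algebra of $G_\simc$, so we may assume that $G=G_\simc$. Let $\mathfrak a\subseteq\cH$ be the two-sided ideal of elements that kill $\pi^I$ for all degenerate $\pi$. By Lemma \ref{lemma-epsilon} it contains $\varepsilon$.

The Iwahori--Hecke algebra of $G_\ad$ is $\cH_\ad=\bigoplus_\omega\cH T_\omega$, where $\omega$ runs through the elements of length zero in the extended affine Weyl group of $G_\ad$. Conjugation by $T_\omega$ is induced by an algebraic automorphism of $G$ that preserves $I$, so it preserves $\mathfrak a$. Hence $\bigoplus_\omega\mathfrak aT_\omega$ is a two-sided ideal of $\cH_\ad$. By Lemma \ref{lemma-identities}(2) it contains $\zeta$. Since $\zeta\in\cH$, we get $\zeta\in\mathfrak a$.
\end{proof}

\section{Whittaker coefficients of Schubert cells}\label{section-local}
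In this section $G$ is a quasi-split reductive group over $\Qp$. We fix a Whittaker datum $(U,\psi=\psi_0\circ\eta)$, with Borel subgroup $B=TU$. We show that, for a sheaf pulled back from $\Bun_G$, only the open Schubert cell can contribute to the Whittaker coefficients.

\subsection{The Beauville--Laszlo map}
Let $\BB^+\subseteq\BB$ be the $v$-sheaves given by the period rings $B^+_{\mathrm{dR}}\subseteq B_{\mathrm{dR}}$, and let $t$ be a uniformizer of $B^+_{\mathrm{dR}}(C)$. Let $\BB_e\subseteq\BB$ be the sheaf of functions on the Fargues--Fontaine curve that are regular away from the untilt and meromorphic along it. The fundamental exact sequence of $v$-sheaves is
\begin{equation}\label{eq-fundamental}
0\to\Qp\to\BB_e\to\BB/\BB^+\to0.
\end{equation}
The preimage in $\BB_e$ of $\AAA^1=t^{-1}\BB^+/\BB^+$ is the Banach--Colmez space $\mathcal{BC}(\cO(1))$, a perfectoid open disc. See \cite[\S II.2]{FS}.

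For a linear algebraic group $P$ over $\Qp$, put $L^+P=P(\BB^+)$, $LP=P(\BB)$ and $L_eP=P(\BB_e)$. Let $\Gr_G=LG/L^+G$, and let $\Bun_G$ be the stack of $G$-bundles on the curve. The Beauville--Laszlo map $\Gr_G\to\Bun_G$ glues a bundle over $\BB^+$ to the trivial bundle over $\BB_e$ \cite[\S III.3]{FS}. By construction, it factors through $[L_eG\backslash\Gr_G]$.

Fix a conjugacy class of minuscule cocharacters of $G_{\overline\QQ_p}$, and let $\Fl\subseteq\Gr_G$ be the corresponding $L^+G$-orbit. It is a flag variety of $G_C$, on which $L^+G$ acts through $G_C$ \cite[Proposition 19.4.2]{SW}. We get a map
$$h\colon[G(\Qp)\backslash\Fl]\to\Bun_G.$$
It is separated, representable in locally spatial diamonds, and cohomologically smooth, because its source is open in a bundle of flag varieties over $\Bun_G$ \cite[Theorem IV.1.19 and its proof]{FS}.

The Schubert cells of $\Fl$ are the affine spaces $S_\lambda=L^+U\cdot t^\lambda$, where $\lambda$ runs through the cocharacters of $T_{\overline\QQ_p}$ in our conjugacy class. The cell $S_\lambda$ is open exactly when $\lambda$ is dominant. We write $Z$ for the union of the other cells. For $M\in\Det(\Bun_G)$, the groups $H^i_c(S_\lambda,h^*M)$ and $H^i(Z,h^*M)$ are smooth representations of $U(\Qp)$, obtained by pushing forward to $[*/U(\Qp)]$.

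\subsection{Vanishing on the non-open cells}
By \eqref{eq-fundamental} we have $[\BB_e\backslash\BB/\BB^+]=[*/\Qp]$. Let $\cL$ be the rank one local system on $\BB/\BB^+$ obtained by pulling back $\psi_0$ from this quotient. It is multiplicative: its pullback under addition is $\cL\boxtimes\cL$.

\begin{lemma}\label{lemma-AS}
For every $v$-stack $Y$ and all $M,M'\in\Det(Y)$, we have
$$\RHom_{Y\times\AAA^1}(M\boxtimes\Lambda,\,M'\boxtimes\cL)=0.$$
\end{lemma}
\begin{proof}
The map $Y\times\AAA^1\to Y\times[*/\Qp]$ is a torsor under $\mathcal{BC}(\cO(1))$. Pullback along such a torsor is fully faithful \cite[Proposition V.2.1]{FS}. So it suffices to show that every morphism $M\boxtimes\Lambda\to M'[n]\boxtimes\psi_0$ on $Y\times[*/\Qp]$ is zero. As $\Qp$ is abelian, each $b\in\Qp$ defines an automorphism of the identity functor of $\Det(Y\times[*/\Qp])$. It acts by $1$ on the source and by $\psi_0(b)$ on the target. Now choose $b$ with $\psi_0(b)\neq1$.
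\end{proof}

\begin{prop}\label{prop-cell}
If $\lambda$ is not dominant, then $H^i_c(S_\lambda,h^*M)_{U,\psi}=0$ for all $i$ and all $M\in\Det(\Bun_G)$.
\end{prop}
\begin{proof}
Put $\cY=[U(\Qp)\backslash S_\lambda]$, and let $f\colon\cY\to[*/U(\Qp)]$ be the projection. It is cohomologically smooth, and $f^!\Lambda\simeq\Lambda[2\dim S_\lambda]$. Indeed, the equivariant structure on the dualizing complex of $S_\lambda$ is given by a smooth character of $B(\Qp)$, and such a character is trivial on $U(\Qp)$. Hence the linear dual of $R\Gamma_c(S_\lambda,h^*M)_{U,\psi}$ is
$$\RHom(Rf_!h^*M,\psi)=\RHom_\cY(h^*M,f^*\psi)[2\dim S_\lambda].$$
We show that the right side is zero.

Let $J=t^\lambda L^+Ut^{-\lambda}$ be the stabilizer of $t^\lambda\in\Gr_G$ in $LU$, and put $J^+=J\cap L^+U$. Then $S_\lambda=L^+U/J^+$. Applying \eqref{eq-fundamental} along a central series of $U$, we find $LU=L_eU\cdot L^+U$ and $L_eU\cap L^+U=U(\Qp)$ as $v$-sheaves. So we can rewrite $\cY$ and define a map $q$ as follows:
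$$\cY=[L_eU\backslash LU/J^+]\xrightarrow{\ q\ }\cY'=[L_eU\backslash LU/J].$$
The map $\cY\to\Bun_G$ factors through $q$, because $u\mapsto ut^\lambda$ defines a map $\cY'\to[L_eG\backslash\Gr_G]$. Thus $h^*M|_\cY=q^*M'$ for some $M'\in\Det(\cY')$. On the other hand, $f^*\psi$ is the pullback of $\psi_0$ along the map $\cY\to[\BB_e\backslash\BB/\BB^+]$ induced by $\eta$.

Next we compute the fiber $J/J^+$ of $q$. For each root $\alpha$ of $U_{\overline\QQ_p}$, choose a parametrization $x_\alpha$ of its root group. Then $J$ is the product, in any order, of the groups $x_\alpha(t^{\langle\alpha,\lambda\rangle}\BB^+)$, and $\langle\alpha,\lambda\rangle\in\{-1,0,1\}$. The factors with $\langle\alpha,\lambda\rangle\geq0$ lie in $J^+$, and the remaining factors commute with each other. Hence
$$J/J^+=\prod_{\langle\alpha,\lambda\rangle=-1}t^{-1}\BB^+/\BB^+$$
is an affine space, and $\eta$ induces a linear form $J/J^+\to\AAA^1\subseteq\BB/\BB^+$. Since $\lambda$ is not dominant, a simple root occurs in the product. So this linear form is nonzero, and we can write $J/J^+=\AAA^r\times\AAA^1$ in such a way that it is the last coordinate.

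Let $Y\to\cY'$ be a map that lifts to a point $u\in LU(Y)$. Then $Y\times_{\cY'}\cY=Y\times J/J^+$, which maps to $\cY$ by $j\mapsto uj$. We have $\eta(uj)=\eta(u)+\eta(j)$, and $\cL$ is multiplicative. So the pullback of $f^*\psi$ to $Y\times\AAA^r\times\AAA^1$ is $\eta(u)^*\cL\boxtimes\Lambda\boxtimes\cL$. The pullback of $q^*M'$ comes from $Y$. Lemma \ref{lemma-AS}, applied to $Y\times\AAA^r$, now gives
$$\RHom_{Y\times_{\cY'}\cY}(q^*M',f^*\psi)=0.$$
This holds for every term $Y$ of the \v Cech nerve of the cover $LU\to\cY'$. By $v$-descent, $\RHom_\cY(q^*M',f^*\psi)=0$.
\end{proof}

\begin{cor}\label{cor-Z}
We have $H^i(Z,h^*M)_{U,\psi}=0$ for all $i$ and all $M\in\Det(\Bun_G)$.
\end{cor}
\begin{proof}
The variety $Z$ is proper and is stratified by the $S_\lambda$ with $\lambda$ not dominant. Apply excision, Proposition \ref{prop-cell}, and the exactness of twisted coinvariants.
\end{proof}

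\section{Cohomology of Shimura varieties below the middle degree}\label{section-global}
We now prove Theorem \ref{thm-degenerate}, first in the Hodge type case, and then deduce Theorem \ref{thm-main}.

\subsection{Shimura varieties of Hodge type}\label{subsection-Hodge}
In this subsection $(\sG,\sX)$ is of Hodge type, $\sG_\ad$ has no $\QQ$-factor that is compact over $\RR$, and $K^p$ is sufficiently small. Let $\cS_{K_p}\subseteq\cS^*_{K_p}$ be the adic spaces over $C$ attached to $\Sh_{K^pK_p}$ and its minimal compactification. The diamond $\cS=\varprojlim\cS_{K_p}$ carries an action of $G(\Qp)$, which we write on the left, and $[K_p\backslash\cS]=\cS_{K_p}$. Let $\pi_\HT\colon\cS\to\Fl$ be the Hodge--Tate period map, where $\Fl\subseteq\Gr_G$ is attached to the inverse of the Hodge cocharacter. It is $G(\Qp)$-equivariant.

\subsubsection{The quoted results}

\begin{thm}[Kim]\label{thm-igusa}
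There is a $v$-stack $\Igs$ and a Cartesian square
$$\begin{tikzcd}
{[G(\Qp)\backslash\cS]}\ar[r,"\pi_\HT"]\ar[d]&{[G(\Qp)\backslash\Fl]}\ar[d,"h"]\\
\Igs\ar[r,"\bar\pi_\HT"]&\Bun_G.
\end{tikzcd}$$
\end{thm}
This is the square of \cite[Theorem D]{Kim} for the entire Shimura variety, divided by $K^p\times G(\Qp)$ and base changed to $C$. It extends the constructions of \cite{Zhang,DHKZ1} on the good reduction locus. See also \cite[\S1.2]{DHKZ2}.

\begin{thm}[Scholze]\label{thm-affinoid}
Every point of $\Fl$ has a quasi-compact open neighborhood $V$ with the following property. For all sufficiently small $K_p$ there is an affinoid open $Y\subseteq\cS^*_{K_p}$ whose preimage in $\cS$ is $\pi_\HT^{-1}(V)$.
\end{thm}
For Siegel varieties this is part of \cite[Theorem 3.3.18]{Sch15}. The general case follows by pulling back along a symplectic embedding, which is compatible with $\pi_\HT$ and induces finite maps of minimal compactifications. Compare \cite[Theorem 4.1.1]{Sch15} and \cite[\S2.1]{CS17}.

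\begin{thm}[Artin vanishing]\label{thm-artin}
If $Y$ is an affinoid rigid space over $C$, then $H^m(Y,\Lambda)=0$ for $m>\dim Y$.
\end{thm}
This is the case of constant coefficients, with $\ell\neq p$, of \cite[Theorem 7.3]{BhM}, combined with Huber's comparison between $Y$ and $\operatorname{Spec}\cO(Y)$ \cite[\S3.2]{Huber}. See also \cite{Hansen}.

\subsubsection{A weak Lefschetz theorem}

\begin{lemma}\label{lemma-Lefschetz}
Let $\cX^*$ be a proper rigid space of pure dimension $d$ over $C$, and let $j\colon\cX\to\cX^*$ be a smooth dense Zariski open subspace. Let $Y\subseteq\cX^*$ be an affinoid open, with closure $\overline Y$ in the adic space. Then $H^i(\cX,\Lambda)\to H^i(\cX\setminus\overline Y,\Lambda)$ is injective for $i<d$.
\end{lemma}
\begin{proof}
By Poincar\'e duality we must show that $H^m_c(\cX\setminus\overline Y,\Lambda)\to H^m_c(\cX,\Lambda)$ is surjective for $m>d$. Its cokernel embeds in $H^m(\overline Y,j_!\Lambda)$. Put $\partial=\cX^*\setminus\cX$. There is an exact sequence
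$$H^{m-1}(\overline Y\cap\partial,\Lambda)\to H^m(\overline Y,j_!\Lambda)\to H^m(\overline Y,\Lambda).$$
Passing from a quasi-compact open to its closure only adds points of higher rank, and does not change cohomology with constant coefficients. So the outer terms are $H^{m-1}(Y\cap\partial,\Lambda)$ and $H^m(Y,\Lambda)$. Both vanish by Theorem \ref{thm-artin}, since $Y\cap\partial$ is affinoid of dimension at most $d-1$.
\end{proof}

Let $\cF=R\pi_{\HT*}\Lambda\in\Det([G(\Qp)\backslash\Fl])$ be the direct image along the upper arrow of Theorem \ref{thm-igusa}. It is bounded below. Let $V\subseteq\Fl$ be a quasi-compact open, and let $K_p$ be an open pro-$p$ subgroup that preserves $V$; every small enough $K_p$ does. The map $[K_p\backslash V]\to[*/K_p]$ is qcqs, and the map $[K_p\backslash V]\to[G(\Qp)\backslash\Fl]$ is \'etale. By base change and the exactness of $K_p$-invariants,
\begin{equation}\label{eq-sections}
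H^i(V,\cF)^{K_p}=H^i([K_p\backslash V],\cF)=H^i(K_p\backslash\pi_\HT^{-1}(V),\Lambda).
\end{equation}
In particular, $H^i(\Fl,\cF)=H^i(K^p)$ as smooth representations of $G(\Qp)$.

Now suppose that $G$ is quasi-split. Fix a Whittaker datum $(U,\psi)$, and let $Z\subseteq\Fl$ be as in \S\ref{section-local}.

\begin{prop}\label{prop-injective}
The restriction map $H^i(\Fl,\cF)\to H^i(Z,\cF)$ is injective for $i<d$.
\end{prop}
\begin{proof}
Let $v$ lie in the kernel. As a diamond, $Z$ is the limit of its quasi-compact open neighborhoods. By continuity, $v$ vanishes on one of them, say $V'$.

The open cell $\Fl\setminus Z$ is an affine space, with coordinates indexed by certain positive roots. Let $\gamma\in T(\Qp)$ be the value at $p$ of the sum of the positive coroots. It multiplies each coordinate by a positive power of $p$. Choose a neighborhood $V$ of the origin as in Theorem \ref{thm-affinoid}. The closed set $\Fl\setminus V'$ is quasi-compact, so it is bounded in the open cell. Hence $\gamma^n(\Fl\setminus V')\subseteq V$ for large $n$. Replacing $v$ and $V'$ by their translates under $\gamma^n$, we may assume that $\Fl=V\cup V'$.

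Choose a pro-$p$ group $K_p$ so small that it fixes $v$, preserves $V$ and $V'$, and admits an affinoid $Y$ as in Theorem \ref{thm-affinoid}. By \eqref{eq-sections}, $v$ is a class in $H^i(\cS_{K_p},\Lambda)$ that vanishes on $K_p\backslash\pi_\HT^{-1}(V')$. This open set contains $\cS_{K_p}\setminus\overline Y$. So $v=0$ by Lemma \ref{lemma-Lefschetz}.
\end{proof}

\begin{cor}\label{cor-Hodge}
Under the assumptions of this subsection, if $G$ is quasi-split, then $H^i(K^p)$ is degenerate for $i<d$.
\end{cor}
\begin{proof}
By Theorem \ref{thm-igusa} and smooth base change, $\cF=h^*R\bar\pi_{\HT*}\Lambda$. So $H^i(Z,\cF)_{U,\psi}=0$ by Corollary \ref{cor-Z}. By Proposition \ref{prop-injective} and exactness, $H^i(K^p)_{U,\psi}=0$. The Whittaker datum was arbitrary.
\end{proof}

\subsection{From Hodge type to abelian type}\label{subsection-abelian}
We will use the following observation twice. Suppose that a profinite group $\Delta$ acts smoothly on a degenerate representation $\pi$, commuting with the $p$-adic group. Then every $H^a(\Delta,\pi)$ is degenerate, because the spaces of continuous cochains are filtered colimits of finite sums of copies of $\pi$.

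\begin{proof}[Proof of Theorem \ref{thm-degenerate}]
Let $\sH$ be the product of the $\QQ$-simple factors of $\sG_\simc$ that are not compact over $\RR$. By strong approximation, $\sH(\QQ)$ is dense in $\sH(\AAA_f)$. In this proof ``degenerate'' refers to the action of $\sH(\Qp)$, which is enough by \S\ref{subsection-notation}.

Take a datum $(\sG',\sX')$ of Hodge type as in the definition of abelian type. The points of $\sX'$ project trivially to the compact factors of $\sG'_\ad$. So we may replace $\sG'$ by the subgroup generated by its connected center and the image of $\sH$. Then \S\ref{subsection-Hodge} applies to $(\sG',\sX')$, we have $\sG'_\simc=\sH$, and $\sH\to\sG$ factors through $\sG'_\der$. By real approximation, after conjugating by an element of $\sG_\ad(\QQ)$ we may assume that $\sX$ and $\sX'$ have a common component $\sX^+$.

The image of $\sX^+\times\{1\}$ in $\Sh_K$ is a component $\Gamma_K\backslash\sX^+$. Here $\Gamma_K$ is a torsion-free arithmetic subgroup of $\sH_\ad(\QQ)^+$, namely the image of $\sG(\QQ)_+\cap K$. Put
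$$\bH^i(\sG)=\varinjlim_KH^i(\Sh_K,\Lambda),\qquad\bH^i_+(\sG)=\varinjlim_KH^i(\Gamma_K\backslash\sX^+,\Lambda),$$
and define $\Gamma'_{K'}$, $\bH^i(\sG')$ and $\bH^i_+(\sG')$ in the same way.

\emph{Step 1: $\bH^i(\sG)$ is degenerate if and only if $\bH^i_+(\sG)$ is, and likewise for $\sG'$.} The group $\sG(\AAA_f)$ acts transitively on the profinite set $\varprojlim\pi_0(\Sh_K)$, and $\sH(\AAA_f)$ acts trivially on it by strong approximation. The space $\bH^i(\sG)$ is a module over the ring of locally constant functions on this set. Its localizations at the points of the set are the twists of $\bH^i_+(\sG)$ by the conjugation action of $G(\Qp)$ on $\sH(\Qp)$. Twisted coinvariants commute with localization, which proves the claim. By Corollary \ref{cor-Hodge}, it follows that $\bH^i_+(\sG')$ is degenerate for $i<d$.

\emph{Step 2: $\bH^i_+(\sG)$ is degenerate for $i<d$.} The groups $\Gamma'_{K'}$ are cofinal among the images of the congruence subgroups of $\sG'_\der(\QQ)_+$. Let $\mathscr A$ be the completion of $\sH_\ad(\QQ)^+$ for the topology that they define; see \cite[\S\S2.0--2.1]{Del}. Since $\sG'_\der$ maps to $\sG$, each $\Gamma_K$ contains some $\Gamma'_{K'}$, necessarily with finite index. So the closure $\overline\Gamma_K\subseteq\mathscr A$ is profinite, and it is the Galois group of the tower $(\Gamma'_{K'}\backslash\sX^+)_{K'}$ over $\Gamma_K\backslash\sX^+$. Put $\Delta=\bigcap_K\overline\Gamma_K$. The colimit over $K$ of the Hochschild--Serre spectral sequences is
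\begin{equation}\label{eq-HS}
H^a(\Delta,\bH^b_+(\sG'))\Longrightarrow\bH^{a+b}_+(\sG).
\end{equation}
The maps $\sH(\QQ)\to\sH_\ad(\QQ)^+\to\sH_\ad(\AAA_f)$ extend by continuity to homomorphisms
$$\sH(\AAA_f)\xrightarrow{\ \iota\ }\mathscr A\xrightarrow{\ \kappa\ }\sH_\ad(\AAA_f).$$
By density, the Hecke action of $\sH(\AAA_f)$ on both connected towers is induced by $\iota$, and $\sigma\iota(g)\sigma^{-1}=\iota(\kappa(\sigma)g\kappa(\sigma)^{-1})$ for $\sigma\in\mathscr A$. The group $\kappa(\overline\Gamma_K)$ lies in the image of $K$, so $\kappa(\Delta)=1$. Hence $\Delta$ commutes with the image of $\iota$. Thus \eqref{eq-HS} is $\sH(\Qp)$-equivariant, and its terms with $b<d$ are degenerate by the observation above.

\emph{Step 3.} By Steps 1 and 2, $\bH^i(\sG)$ is degenerate for $i<d$. The tower $(\Sh_K)_K$ is Galois over $(\Sh_{K^pK_p})_{K_p}$. Its group $\overline{K^p}$ is a quotient of $K^p$ and commutes with $G(\Qp)$. The theorem follows from the spectral sequence $H^a(\overline{K^p},\bH^b(\sG))\Rightarrow H^{a+b}(K^p)$ and the same observation.
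\end{proof}

\subsection{Torsion vanishing}\label{subsection-vanishing}
Let $(\sG,\sX)$ be of abelian type with $G$ unramified, and let $K^p$ be neat. We use the notation of \S\ref{section-Hecke}. Let $K_1,K_2\supseteq I$ be open compact subgroups. A finitely supported function on $K_2\backslash G(\Qp)/K_1$ defines a Hecke operator $H^i(\Sh_{K^pK_1},\Lambda)\to H^i(\Sh_{K^pK_2},\Lambda)$, and composition of operators is given by convolution. The center of $\sG$ causes no difficulty here, since all the level groups involved contain the maximal compact subgroup of the center of $G(\Qp)$.

\begin{prop}\label{prop-Iwahori}
For $i<d$, the elements $\zeta$ and $D$ are nilpotent on $H^i(\Sh_{K^pI},\Lambda)$.
\end{prop}
\begin{proof}
Choose $x_0\in X$ so dominant that $z=e^{x_0}\zeta$ is an $R$-linear combination of elements $T_{x(p)}$ with $x$ dominant. Since $A$ is commutative and $D=\zeta\bar\zeta$, it suffices to show that $z$ is nilpotent.

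Write $I=T(\FF_p)\ltimes I^+$, where $I^+$ is the pro-$p$ radical. The covering $\Sh_{K^pI^+}\to\Sh_{K^pI}$ is Galois, and its group $\Theta$ is a quotient of $T(\FF_p)$. As $I^+$ is pro-$p$, its Hochschild--Serre spectral sequence reads
$$H^a\bigl(\Theta,H^b(K^p)^{I^+}\bigr)\Longrightarrow H^{a+b}(\Sh_{K^pI},\Lambda).$$
For $g=x(p)$ we have $I\cap gIg^{-1}=T(\FF_p)\ltimes(I^+\cap gI^+g^{-1})$, and $g$ commutes with $T(\FF_p)$. So the correspondence $[I^+gI^+]$ is a $\Theta$-torsor over the correspondence $[IgI]$. Therefore $z$ acts on the spectral sequence. On $E=H^b(K^p)^{I^+}$ it acts through the corresponding combination $z^+$ of the operators $[I^+gI^+]$. These are again given by \eqref{eq-Up}, so $z^+$ restricts to $z$ on $E^\Theta=H^b(K^p)^I$.

Let $b<d$. By Theorem \ref{thm-degenerate} and Proposition \ref{prop-zeta}, $z^+$ kills $E^\Theta$. The space $E$ is finite-dimensional. So there is a $\Theta$-stable decomposition $E=E_0\oplus E_1$, with $z^+$ nilpotent on $E_0$ and invertible on $E_1$. Then $E_1^\Theta=0$. Write the abelian group $\Theta$ as $\Theta_\ell\times\Theta'$, where $\Theta_\ell$ is its Sylow $\ell$-subgroup. A nonzero representation of an $\ell$-group over $\Lambda$ has nonzero invariants, so $E_1^{\Theta'}=0$. Hence $H^a(\Theta,E_1)=H^a(\Theta_\ell,E_1^{\Theta'})=0$ for all $a$. Thus $z$ is nilpotent on every term with $b<d$, and the proposition follows.
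\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $K=K^pK_0$ and $i<d$. By Lemma \ref{lemma-identities}(1), for every $n\geq0$ the composition
$$H^i(\Sh_K,\Lambda)\xrightarrow{\text{pullback}}H^i(\Sh_{K^pI},\Lambda)\xrightarrow{\ \zeta D^n\ }H^i(\Sh_{K^pI},\Lambda)\xrightarrow{\text{trace}}H^i(\Sh_K,\Lambda)$$
is $p^ND^{n+1}$. By Proposition \ref{prop-Iwahori}, $D$ is therefore nilpotent on $H^i(\Sh_K,\overline\FF_\ell)$, for every $\ell\neq p$.

We deduce the same in characteristic zero. The exponents occurring in $D$ lie in the coroot lattice, and $q_{x(p)}$ is an even power of $p$ for dominant $x$ in that lattice. So the function $D\one_{K_0}$ takes values in $\ZZ[1/p]$, and it acts on the finitely generated $\ZZ[1/p]$-module $L=H^i(\Sh_K,\ZZ[1/p])$. For each prime $\ell'\neq p$, the group $L/\ell'L$ embeds in $H^i(\Sh_K,\overline\FF_{\ell'})$. Hence the non-leading coefficients of the characteristic polynomial of $D$ on $L/L_{\mathrm{tors}}$ are divisible by every such $\ell'$, so they vanish. Thus $D$ is nilpotent on $H^i(\Sh_K,\overline\QQ_\ell)$.

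Now let $\Lambda$ be $\overline\FF_\ell$ or $\overline\QQ_\ell$. The transpose of $D$ under Poincar\'e duality is $\bar D=D$. So $D$ is also nilpotent on $H^{2d-i}_c(\Sh_K,\Lambda)$. If $\xi$ is generic, then $D$ is invertible after localization at $\xi$, by Lemma \ref{lemma-generic}. Hence $H^i(\Sh_K,\Lambda)_\xi$ and $H^{2d-i}_c(\Sh_K,\Lambda)_\xi$ vanish for $i<d$. There is no cohomology outside the degrees $[0,2d]$, so the proof is complete.
\end{proof}

\subsection{Other levels at $p$}\label{subsection-levels}
This subsection is not needed for Theorem \ref{thm-main}. Let $K_p\subseteq G(\Qp)$ be any open compact subgroup containing $I$. Up to conjugacy, this includes all quasi-parahoric subgroups. The map $f\mapsto f\one_{K_p}$ sends $A^{W_0}$ to the center of the Hecke algebra of $K_p$, so we can still localize at $\xi$. The following lemma replaces Lemma \ref{lemma-identities}(1).

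\begin{lemma}\label{lemma-split}
There are an integer $m\geq0$ and a left $K_p$-invariant function $y\in\cH$ with $y\one_{K_p}=D^m\one_{K_p}$.
\end{lemma}
\begin{proof}
We first show that $M=\cH\one_{K_p}$ is a free $A$-module. Let $\pi=R[G(\Qp)/K_p]$. The elements $g\in G(\Qp)$ that normalize $T$ represent all double cosets for $(I,K_p)$, and also for $(U(\Qp),K_p)$. For such $g$, the function $T_g\one_{K_p}$ is a power of $p$ times the characteristic function of $IgK_p$. So $M=\pi^I$. By Lemma \ref{lemma-Jacquet}, $M$ embeds in $\pi_U=R[U(\Qp)\backslash G(\Qp)/K_p]$, and $e^x$ acts as a unit of $R$ times $x(p)$. For sufficiently dominant $x$ we have $Ix(p)gK_p=U(\Zp)x(p)gK_p$. Hence the image of $M$ contains the class of $x(p)g$, and therefore that of $g$. Thus $M\simeq\pi_U$. This module is free, because $K_p$ is compact and so $X$ acts freely on $U(\Qp)\backslash G(\Qp)/K_p$.

Now invert $D$, and indicate this by a prime. By \eqref{eq-Ts}, $\cH'$ is the subring of $F\rtimes W_0$ generated by $A'$ and the elements $(1-e^a)^{-1}(1-s_a)$ for simple $a$. In particular, $\cH'$ contains $W_0$, and $s_a$ is congruent to the identity modulo $1-e^a$ on every $\cH'$-module. The surjection $\cH'\to M'$ has an $A'$-linear section. If $\sigma$ is such a section, then by this congruence so is
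$$\partial_a\sigma=(1-e^a)^{-1}(\sigma-e^a\,s_a\circ\sigma\circ s_a).$$
The elements $\partial_a=(1+s_a)(1-e^a)^{-1}$ of $F\rtimes W_0$ are the Demazure operators, and they satisfy the braid relations \cite{Dem}. Apply them to $\sigma$ along a reduced word for $w_0$. The result $\tilde\sigma$ does not depend on the word, and the word can begin with any simple reflection. So $\tilde\sigma$ commutes with $W_0$. It is then $\cH'$-linear, as $\cH'$ is torsion-free over $A'$.

Choose $m$ so that $y=D^m\tilde\sigma(\one_{K_p})$ lies in $\cH$. Then $y\one_{K_p}=D^m\one_{K_p}$. Also $\one_{K_p}y=[K_p:I]\,y$, so $y$ is left $K_p$-invariant, since $R$ is torsion-free.
\end{proof}

\begin{thm}\label{thm-levels}
Let $(\sG,\sX)$ be of abelian type with $G$ unramified. Let $K^p$ be neat, let $K_p\supseteq I$, and let $\Lambda$ be $\overline\FF_\ell$ or $\overline\QQ_\ell$. If $\xi$ is generic, then $H^i(\Sh_{K^pK_p},\Lambda)_\xi=0$ for $i<d$, and $H^i_c(\Sh_{K^pK_p},\Lambda)_\xi=0$ for $i>d$.
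\end{thm}
\begin{proof}
Take $y$ and $m$ as in Lemma \ref{lemma-split}. On $H^i(\Sh_{K^pK_p},\overline\FF_\ell)$, the operator $D^{m+n}$ is the composition of the pullback to level $I$, the operator $D^n$, and the Hecke operator defined by $y$. By Proposition \ref{prop-Iwahori}, it is zero for $i<d$ and large $n$. The rest of the proof of Theorem \ref{thm-main} applies without change.
\end{proof}

\end{document}
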